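\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{informal}{Informal version of Theorem \ref{main}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\jj}{\mathtt{j}}
\newcommand{\uu}{\mathtt{u}}
\newcommand{\vv}{\mathtt{v}}
\newcommand{\ww}{\mathtt{w}}
\newcommand{\zz}{\mathtt{z}}
\newcommand{\pre}{\mathtt{a}}
\newcommand{\CC}{\mathsf{C}}
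\newcommand{\RR}{\mathsf{R}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\underline{\alpha}}
\newcommand{\ua}{\overline{\alpha}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimaff}{dim_{aff}}

\begin{document}

\title{Fibered tangents of self-affine sets without a projection condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a strongly separated planar self-affine set whose linear parts are strongly irreducible and proximal. We prove that, at almost every point with respect to any self-affine measure of dimension at least one, every tangent set is a rotated copy of $(\R\times C)\cap B(0,1)$ with $C$ closed and porous. Nothing is assumed about projections, and the bound one cannot be lowered. The main step is to show that, above dimension one, every projection of such a measure is absolutely continuous.
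\end{abstract}

\maketitle

\section{Introduction}

A tangent set is a limit of magnifications of a set about a fixed point. Magnifying a self-similar set reveals little that is new, because its small pieces are copies of the whole. The pieces of a self-affine set, by contrast, become more and more eccentric. A small ball meets only a short stretch of each long and thin piece, and one expects these stretches to look like parallel line segments even when the set is totally disconnected.

Bandt and K\"aenm\"aki \cite{BK} confirmed this for a class of carpets. K\"aenm\"aki, Koivusalo, and Rossi \cite{KKR} treated general strongly separated planar systems with distinct Lyapunov exponents. They proved that, at almost every point, each tangent set is either a product of a line and a porous set, or a single segment which may end inside the unit ball. Both papers impose a \emph{projection condition}: the projections of the set in the relevant directions have to be intervals. Products of Cantor sets show that some hypothesis is needed, and it is asked in \cite{KKR} when exactly the fibered structure appears.

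Later work has concentrated on weak tangents, for which the base point may move. Projection conditions are used to find lines in weak tangents in \cite{BKR,Ro}. Without them, the results of \cite{BKY,AR} describe the dimensions of certain weak tangents and their slices. Kempton \cite{Ke} studied the scenery flow of self-affine measures under the assumption that typical projections are absolutely continuous. We know of no earlier result that produces lines in all tangent sets without an assumption on projections. The purpose of this article is to prove one.

Let $m\ge2$, and let $f_i(x)=A_ix+b_i$, $i\in I=\{1,\dots,m\}$, be invertible affine maps of $\R^2$ with $\|A_i\|<1$. Their {\bf self-affine set} is the non-empty compact set $E=\bigcup_if_i(E)$. Throughout we assume the {\bf strong separation condition}, which says that the sets $f_i(E)$ are pairwise disjoint. A probability vector $p$ with positive entries determines the {\bf self-affine measure} $\mu=\sum_ip_if_i\mu$. The system is {\bf strongly irreducible} if no finite union of lines through the origin is invariant under every $A_i$, and {\bf proximal} if some product of the $A_i$ has eigenvalues of different moduli. These two properties hold for an open and dense set of tuples of matrices; see \cite[Theorem 1.3]{BKK}.

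\begin{informal}
Suppose that either
\begin{itemize}
\item[(A)] the system is strongly irreducible and proximal, and $\dimh\mu\ge1$, or
\item[(B)] the Lyapunov exponents are distinct and sufficiently many projections of $E$ contain an interval.
\end{itemize}
Then for $\mu$-almost every $x$ there is a rotation $\OO$ such that every tangent set of $E$ at $x$ has the form $\OO((\R\times C)\cap B(0,1))$, where $C$ is closed and porous.
\end{informal}

Part (A) is the main point. It fails if the number one is replaced by any smaller number (Example \ref{ex:sharp}), and it fails without the irreducibility assumption (Corollary \ref{cor}). Part (B) contains the theorem of \cite{KKR} and shows that the segments with an endpoint inside the ball, which that theorem allows, do not occur.

Part (A) rests on a projection theorem of independent interest, Theorem \ref{ac}: \emph{if the system is strongly irreducible and proximal and $\dimh\mu>1$, then every orthogonal projection of $\mu$ is absolutely continuous, with a density that is H\"older continuous in $L^1$.} These projections were known to have dimension one \cite{BHR,BKK}. Algom, Rodriguez Hertz, and Wang \cite[Theorem 1.3]{ARW} recently proved absolute continuity when the correlation dimension of $\mu$ and the Frostman dimension of the Furstenberg measure add up to more than two. They need no separation condition. Under strong separation, Theorem \ref{ac} removes the Furstenberg measure from the hypothesis and reaches Marstrand's threshold. In this setting it also answers the planar case of a question of Jin and Sahlsten \cite{JS}.

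Here is a concrete consequence, proved in \S\ref{sec:discussion}.

\begin{corollary}\label{cor}
Let $D=\diag(\frac13,\frac14)$, let $b_1,\dots,b_4$ be the points of $\{0,\frac23\}\times\{0,\frac34\}$, and let $p$ be uniform. If $A_i=D$ for all $i$, then no tangent set of $E$ contains a line segment. But for all $(A_1,\dots,A_4)$ in an open and dense subset of a neighborhood of $(D,D,D,D)$, every tangent set at $\mu$-almost every point is a rotated copy of $(\R\times C)\cap B(0,1)$ with $C$ closed and porous, although the projection condition of \cite{KKR} fails.
\end{corollary}

\section{Preliminaries}

Write $B=B(0,1)$ for the closed unit ball. After a translation and a scaling we may assume that $0\in E$ and $f_i(B)\subset B$ for all $i$. Let $d=\min_{i\ne j}\dist(f_i(E),f_j(E))>0$. Lebesgue measure on $\R$ is $\LL$, and $[F]_r$ is the closed $r$-neighborhood of $F$. Positive constants $c$ and $C$, and those implicit in $\lesssim$ and $O(\cdot)$, may change from line to line.

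\subsection{Symbolic space}
Let $I^*$ be the set of finite words. For $\jj=j_1\cdots j_k$ put $f_\jj=f_{j_1}\circ\dots\circ f_{j_k}$, $A_\jj=A_{j_1}\cdots A_{j_k}$, $p_\jj=p_{j_1}\cdots p_{j_k}$, and $E_\jj=f_\jj(E)$. For $\ii\in I^\N$, let $\ii|_n$ be the first $n$ letters, let $\sigma$ be the left shift, and let $\pi(\ii)=\lim_nf_{\ii|_n}(0)$. Then $\mu=\pi\nu_p$, where $\nu_p$ is the Bernoulli measure. The symbols $\PP$ and $\EE$ refer to words whose letters are independent with law $p$. The entropy is $h=-\sum_ip_i\log p_i$.

For an affine map $\psi$ of the plane let $\|\psi\|=\max_{x\in B}|\psi(x)|$. The norm of the linear part of $\psi$ is at most $\|\psi\|$.

\subsection{Orientation of construction cylinders}
Let $\alpha_1(\jj)\ge\alpha_2(\jj)$ be the lengths of the principal semiaxes of $A_\jj(B)$, and let $\vartheta_1(\jj),\vartheta_2(\jj)\in S^1$ be their directions. Put $\la=\min_i\alpha_2(i)$ and $\ua=\max_i\alpha_1(i)$. The {\bf Lyapunov exponents} $0<\lambda_1\le\lambda_2$ are the almost sure limits of $-\frac1n\log\alpha_k(\ii|_n)$. If $\lambda_1<\lambda_2$, then almost surely $\vartheta_1(\ii|_n)$ converges, up to sign, to a vector $\vartheta(\ii)$; see \cite[Lemma 2.1]{KKR}. All limit points of $A_{\ii|_n}/\|A_{\ii|_n}\|$ have image $\R\vartheta(\ii)$, so
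\begin{equation}\label{equiv}
A_{\ii|_n}\vartheta(\sigma^n\ii)\in\R\vartheta(\ii)\qquad\text{for all }n.
\end{equation}

Suppose that the system is strongly irreducible and proximal. We use the following classical facts; see \cite[Chapters 4 and 14]{BQ}. We have $\lambda_1<\lambda_2$, and the law of $\R\vartheta(\ii)$ has no atoms. For each $\eps>0$ there is $c>0$ such that, for all large $k$, all $x,y\in S^1$, and a random $\uu\in I^k$,
\begin{equation}\label{LD}
\PP\bigl(\bigl|\log|A_\uu x|+\lambda_1k\bigr|>\eps k\bigr)\le e^{-ck},\qquad
\PP\bigl(|\ip{y}{A_\uu x}|<e^{-\eps k}|A_\uu x|\bigr)\le e^{-ck}.
\end{equation}
The same holds for $A_\uu^T$. By \eqref{LD} and Cram\'er's theorem, the quantities $\log\alpha_1(\uu)+\lambda_1k$, $\log\alpha_2(\uu)+\lambda_2k$, and $\log p_\uu+hk$ also lie in $[-\eps k,\eps k]$ outside an event of exponentially small probability.

We also need the uniform spectral gap of Li \cite{Li}, in the version for reductive groups given by Li and Sahlsten \cite[Lemma 5.3]{LS}. It applies because the $A_i$ generate a Zariski dense subgroup of $\mathrm{GL}_2$: the Zariski closure contains $\mathrm{SL}_2$, and the determinant takes infinitely many values on it. It yields $C_1\ge1$ and $\varrho<1$ such that
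\begin{equation}\label{SG}
\Bigl|\sum_{\uu\in I^k}p_\uu|A_\uu x|^{\im t}\,\phi\Bigl(\frac{A_\uu x}{|A_\uu x|}\Bigr)\Bigr|\le C_1|t|^{C_1}\varrho^k\|\phi\|_{\mathrm{Lip}}
\end{equation}
for all real $t$ with $|t|\ge C_1$, all $k\in\N$ and $x\in S^1$, and all even Lipschitz functions $\phi$ on $S^1$. Here $\|\phi\|_{\mathrm{Lip}}$ is the sum of the supremum norm and the Lipschitz constant.

\subsection{Projections}
For $\theta\in S^1$, let $E^\theta$, $E^\theta_\jj$, and $\mu_\theta$ be the images of $E$, $E_\jj$, and $\mu$ under $x\mapsto\ip\theta x$. Then $E^\theta\subset[-1,1]$ and
\begin{equation}\label{rescale}
E^\theta_{\uu\jj}=S_\uu(E_\jj^{\theta_\uu}),\qquad\text{where}\quad\theta_\uu=\frac{A_\uu^T\theta}{|A_\uu^T\theta|}\quad\text{and}\quad S_\uu(s)=\ip{\theta}{f_\uu(0)}+|A_\uu^T\theta|s.
\end{equation}
The affinity dimension $\dimaff$ is an upper bound for $\dimh E$. It exceeds one precisely when $\sum_{\ww\in I^k}\|A_\ww\|$ grows exponentially in $k$. For strongly irreducible and proximal systems we use three results.
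\begin{itemize}
\item[(D1)] $\dimh\mu$ equals the Lyapunov dimension \cite{BHR}. In particular, $\dimh\mu=h/\lambda_1$ if $h\le\lambda_1$, and $\dimh\mu>1$ if $h>\lambda_1$.
\item[(D2)] Every $\mu_\theta$ is exact dimensional with dimension $\min\{1,\dimh\mu\}$ \cite[Theorem 1.1]{BKK}.
\item[(D3)] If $\dimaff<2$, then $\dimh\mu<\dimaff$ \cite{MSe}.
\end{itemize}

\begin{lemma}\label{avoid}
Let $\theta\in S^1$, $F\subset\R$, and $c_0>0$. Suppose that every $E^\theta_\uu$ contains a point at distance at least $c_0|A_\uu^T\theta|$ from $F$. Then $\mu_\theta([F]_r)\le Cr^\kappa$ for all $r>0$, where $C,\kappa>0$ depend only on $c_0$, $p$, and the system.
\end{lemma}

\begin{proof}
Choose $k$ with $2\ua^k\le c_0/2$. Each $\uu$ has an extension $\uu\vv$ with $|\vv|=k$ such that $\dist(E^\theta_{\uu\vv},F)\ge\frac12c_0\la^{|\uu|}$. If $r<\frac12c_0\la^{kl}$, a word that projects into $[F]_r$ must avoid such an extension at each of the times $0,k,\dots,lk$. This has probability at most $(1-\min_ip_i^k)^{l+1}$.
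\end{proof}

If $E$ is not contained in a line, which is the case under strong irreducibility, then $\inf_\theta\diam E^\theta>0$. Lemma \ref{avoid} then applies uniformly to singletons, and we obtain $\kappa>0$ such that
\begin{equation}\label{NC}
\mu\{x:|\psi(x)|\le r\|\psi\|\}\le Cr^\kappa
\end{equation}
for all affine $\psi\ne0$ and all $r>0$. Indeed, for a suitable unit vector $e$ we have $\ip e{\psi(x)}=\ip\zeta x+s$ with $|\zeta|+|s|=\|\psi\|$. For $r<\frac12$, the set in \eqref{NC} misses $B$ if $|\zeta|\le\|\psi\|/4$, and otherwise it lies in a strip of width $8r$.

\subsection{Zooming}
A {\bf tangent set} of $E$ at $x\in E$ is a limit in the Hausdorff metric of $t_l^{-1}(E-x)\cap B$, where $t_l\downarrow0$. A {\bf blow-up} is a Kuratowski limit in $\R^2$ of the sets $t_l^{-1}(E-x)$. Every sequence of scales has a subsequence along which a blow-up exists. A set is {\bf porous} if, for some $c>0$, every ball of radius $r\le1$ contains a ball of radius $cr$ that misses the set. Xi \cite{Xi} proved that strongly separated self-affine sets are porous. The blow-ups of $E$ inherit this property.

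\begin{lemma}\label{screen}
If every blow-up at $x$ is invariant under translations along $\vartheta\in S^1$, then every tangent set at $x$ has the form $\OO((\R\times C)\cap B)$, where $C$ is closed and porous and $\OO$ is the rotation taking $(1,0)$ to $\vartheta$.
\end{lemma}

\begin{proof}
We may assume that $\vartheta=(1,0)$. Let $S$ be a tangent set, and let $T=\R\times C'$ be a blow-up along a subsequence of the same scales. Since $T$ is porous, so is $C'$. The set $S$ is closed and lies between $T\cap\operatorname{int}B$ and $T\cap B$. It can therefore differ from $T\cap B$ only at the points $(0,\pm1)$, and we take $C=\{s:(0,s)\in S\}\subset C'$.
\end{proof}

\subsection{Idea of the proof}
At scale $\alpha_2(\ii|_n)$ we see an exponentially short stretch of the cylinder $E_{\ii|_n}$. It looks fibered unless the point lies near an exponentially small gap in the projection of some subcylinder. As in \cite{BK,KKR}, we exclude this with the Borel--Cantelli lemma. The new task is to show that gaps are rare when nothing is known about the projections. We deduce this from the smoothness of a projected measure.

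To prove smoothness we estimate Littlewood--Paley pieces in $L^1$, as in \cite{ARW,JS}, but we do not average over directions. When $h>\lambda_1$, almost every long word ends in a word belonging to a large \emph{cluster}, whose members define nearly equal affine maps that are still separated at a prescribed scale. Exchanging the members of a cluster hardly affects the rest of the word. We place $K$ clusters at very different times, chosen so that all of them act at the same scale. The projection then becomes, conditionally, a convolution of $K$ measures. By \eqref{SG} each factor has a small Fourier transform on average, and $K$ can be as large as we like. Extracting independent summands at a common scale is in the spirit of the variance summation method of Kittle and Kogler \cite{KK}.

\section{Main result}

Recall that the strong separation condition and the positivity of $p$ are standing assumptions.

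\begin{theorem}\label{main}
Suppose that one of the following holds.
\begin{itemize}
\item[(A)] The system is strongly irreducible and proximal, and $\dimh\mu\ge1$.
\item[(B)] We have $\lambda_1<\lambda_2$, and there are $\theta\in S^1$ and $c_0>0$ such that $\PP(\ip{\theta}{\vartheta(\ii)}\ne0)>0$ and, for every $\jj\in I^*$, the set $E^\theta_\jj$ contains an interval of length $c_0|A_\jj^T\theta|$.
\end{itemize}
Then, for $\nu_p$-almost every $\ii$, every tangent set of $E$ at $\pi(\ii)$ has the form $\OO((\R\times C)\cap B(0,1))$, where $C$ is closed and porous and $\OO$ is the rotation taking $(1,0)$ to $\vartheta(\ii)$.

Moreover, if $\dimh E>1$, there is $\gamma>0$, depending only on the system, such that the inequality in \textup{(A)} can be weakened to $\dimh\mu>1-\gamma$.
\end{theorem}

\begin{theorem}\label{ac}
Suppose that the system is strongly irreducible and proximal, and that $h>\lambda_1$ or, equivalently, $\dimh\mu>1$. Then there are $C,\eta>0$ such that, for every $\theta\in S^1$, the measure $\mu_\theta$ has a density $g_\theta$ satisfying
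\[
\|g_\theta(\cdot+r)-g_\theta\|_{L^1}\le C|r|^\eta\qquad\text{for all }r\in\R.
\]
\end{theorem}

\begin{remark}
The hypotheses of \cite[Theorem 3.1]{KKR} imply (B). They require that $\lambda_1<\lambda_2$ and that, for almost every $\ii$ and all large $n$, every $E^{\vartheta(\ii)}_{\ii|_n\jj}$ is a line segment. Let $\Theta$ be the set of $\theta$ for which every $E^\theta_\jj$ is a line segment. By \eqref{rescale}, the direction of $A_{\ii|_n}^T\vartheta(\ii)$ belongs to $\Theta$, and by \eqref{equiv} it is not orthogonal to $\vartheta(\sigma^n\ii)$. Passing to a countable dense subset of $\Theta$ and using the shift invariance of $\nu_p$, we find $\theta\in\Theta$ with $\PP(\ip\theta{\vartheta(\ii)}\ne0)>0$. Since $E$ is totally disconnected and projects onto a segment, it is not contained in a line. Hence $\diam E^\theta_\jj\gtrsim|A_\jj^T\theta|$, and (B) holds.

For a carpet whose weaker average contraction is horizontal, (B) holds as soon as the projection to the horizontal axis has non-empty interior.
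\end{remark}

\subsection{Absolute continuity of projections}
In this subsection we assume the hypotheses of Theorem \ref{ac} and write $\lambda=\lambda_1$. The integer $n$ is a large parameter, and
\[
W=\Lambda n,\qquad\text{where }\Lambda=1+\log(1/\la).
\]
Thus $e^{-W}=e^{-n}\la^n$. Constants never depend on $n$ or $\theta$.

Given $\beta>0$ and $G\in\N$, put $N=\lceil e^{\beta n}\rceil$ and $\delta_k=e^{-\lambda(k+G)}$. A {\bf $G$-cluster of length $k$} is a set $\CC\subset I^k$ of $N$ words, all with the same weight $p_\zz$, such that
\begin{equation}\label{cluster}
e^{-W}\delta_k\le\|f_\zz-f_{\zz'}\|\le\delta_k\qquad\text{for all distinct }\zz,\zz'\in\CC.
\end{equation}

\begin{lemma}\label{clusters}
There are $\beta>0$ and $b\in\N$ with the following property. Fix $g\in\N$, and put $G=gn$ and $L=bG$. For all large $n$ there is a family of $G$-clusters $\CC$, of lengths $k(\CC)\le L$, such that the sets $I^{L-k(\CC)}\CC\subset I^L$ are pairwise disjoint and have total probability at least $1-e^{-cn}$.
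\end{lemma}

\begin{proof}
Put $\Delta=(h-\lambda_1)(1-\lambda_1/\lambda_2)>0$ and $\beta=\Delta/2$. Let $\eps>0$ be small, to be fixed below, and let $b=\lceil1/\eps\rceil$.

We choose clusters greedily. Let $\RR_0$ consist of the empty word. For $k=n,2n,\dots,L$, remove from $I^n\RR_{k-n}$ a maximal disjoint family of clusters of length $k$, and call the remainder $\RR_k$. Then $\RR_k$ contains no cluster, and the sets $I^{L-k(\CC)}\CC$ partition $I^L\setminus\RR_L$. It remains to estimate $\PP(\RR_L)$.

Measure the distance between words by $\|f_\zz-f_{\zz'}\|$. We claim that
\begin{equation}\label{count}
\#S\le N^{k/n}\quad\text{whenever }S\subset\RR_k\text{ has constant weight and diameter at most }\delta_k.
\end{equation}
This is clear for $k=0$. Let $k\ge n$. Since $S$ contains no cluster, it is a union of fewer than $N$ sets $S'$ of diameter at most $2e^{-W}\delta_k=2e^{-n}\la^n\delta_k$. If the first $n$ letters of $\zz$ and $\zz'$ are not the same, then $|f_\zz(0)-f_{\zz'}(0)|\ge d\la^n$, because $0\in E$. So, for large $n$, the words of $S'$ share their first $n$ letters. Deleting these letters gives a subset of $\RR_{k-n}$ of constant weight and of diameter at most $2e^{-n}\delta_k\le\delta_{k-n}$. The claim follows by induction.

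Let $a=\lceil\lambda_1L/\lambda_2\rceil$. Call $\ww\in I^L$ typical if
\begin{gather*}
p_{\ww|_a}\ge e^{-ha-\eps L},\qquad p_\ww\le e^{-hL+\eps L},\qquad\alpha_1(\ww)\le e^{-\lambda_1L+\eps L},\\
\alpha_1(\ww|_a)\le e^{-\lambda_1a+\eps L},\qquad\alpha_2(\ww|_a)\le e^{-\lambda_2a+\eps L}.
\end{gather*}
The other words have total probability at most $e^{-cL}$. Typical words have at most $e^{ha+\eps L}$ prefixes $\ww|_a$. Note that $\delta_L\ge e^{-\lambda_1(1+\eps)L}$ and $\lambda_2a\ge\lambda_1L$. Given the prefix, $f_\ww(0)$ lies in the ellipse $f_{\ww|_a}(B)$, which can be covered by $e^{\lambda_1(L-a)+O(\eps L)}$ sets of diameter $\delta_L/2$. The matrices $A_\ww$ of the typical words can be covered by $e^{O(\eps L)}$ sets of diameter $\delta_L/2$. The weight $p_\ww$ takes at most $(L+1)^m$ values. Finally,
\[
ha+\lambda_1(L-a)=hL-\Delta L+O(1).
\]
By \eqref{count}, the typical words in $\RR_L$ therefore have total probability at most
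\[
(L+1)^mN^{L/n}e^{-\Delta L+O(\eps L)}\le(L+1)^m2^{L/n}e^{-\Delta L/2+O(\eps L)}.
\]
The constant in $O(\eps L)$ depends only on the system and $p$. We fix $\eps$ so that the last expression is at most $e^{-\Delta L/4}$ for large $n$.
\end{proof}

\begin{lemma}\label{osc}
There are $C_0\in\N$ and $\alpha>0$ such that the following holds for all large $n$, with $M=C_0n$. We have $\ua^M\le e^{-9W}$, and a random $\uu\in I^M$ satisfies
\[
\bigl|\EE\cos\ip{\zeta}{A_\uu y}\bigr|\le e^{-\alpha n}\qquad\text{whenever}\quad e^W\le|\zeta||y|e^{-\lambda M}\le e^{9W}.
\]
\end{lemma}

\begin{proof}
The first assertion holds for all large $C_0$. For the second we may assume that $|y|=1$. Write $\zeta'=\zeta/|\zeta|$, $V=A_\uu y/|A_\uu y|$, and
\[
Z=\log|\ip\zeta{A_\uu y}|=\log|\zeta|+\log|A_\uu y|+\log|\ip{\zeta'}V|.
\]
By \eqref{LD}, with probability at least $1-e^{-cn}$ we have $|\ip{\zeta'}V|\ge e^{-W/4}$ and $W/2\le Z\le10W$. Here $c$ depends on $C_0$.

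Let $\chi$ be a smooth function that equals one on $[W/2,10W]$ and vanishes outside $[W/2-1,10W+1]$, and whose first two derivatives are bounded by an absolute constant, as is $\chi$ itself. Put $F(s)=\chi(s)\cos e^s$. Let $\phi\colon S^1\to[0,1]$ be even, with $\|\phi\|_{\mathrm{Lip}}\lesssim e^{W/4}$, equal to one where $|\ip{\zeta'}v|\ge e^{-W/4}$ and to zero where $|\ip{\zeta'}v|\le e^{-W/4}/2$. Up to an error $O(e^{-cn})$, the expectation in the lemma equals
\[
\EE[F(Z)\phi(V)]=\frac1{2\pi}\int\widehat F(t)\,|\zeta|^{\im t}\,\EE\bigl[|A_\uu y|^{\im t}\phi_t(V)\bigr]\,dt,\qquad\phi_t(v)=\phi(v)|\ip{\zeta'}v|^{\im t}.
\]
Note that $|\phi_t|\le1$ and $\|\phi_t\|_{\mathrm{Lip}}\lesssim(1+|t|)e^{W/4}$.

Since $\cos e^s=e^{-s}(\sin e^s)'$, integration by parts gives $|\widehat F(t)|\lesssim(1+|t|)e^{-W/2}$. So the range $|t|\le e^{W/8}$ contributes $O(e^{-W/4})$. Since $\|F''\|_{L^1}\lesssim e^{20W}$, the range $|t|\ge e^{21W}$ contributes $O(e^{-W})$. On the remaining range we use $|\widehat F|\lesssim W$ and \eqref{SG}. This gives $O(e^{CW}\varrho^M)$ with $C$ independent of $C_0$, which is $O(e^{-W})$ once $C_0$ is large.
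\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
Let $\omega$ be a Schwartz function such that $\widehat\omega$ is supported in $\{\frac12\le|\xi|\le2\}$ and $\sum_{l\ge1}\widehat\omega(2^{-l}\xi)=1$ for $|\xi|\ge2$. Put $\omega_R(s)=R\omega(Rs)$. We show that, for some $0<\eta<1$ and all large $R$,
\begin{equation}\label{besov}
\sup_\theta\|\omega_R*\mu_\theta\|_{L^1}\lesssim R^{-\eta}.
\end{equation}
This says that the $\mu_\theta$ are bounded in the Besov space $B^\eta_{1,\infty}$, which is equivalent to the theorem \cite[\S2.5.12]{Tr}.

\emph{Step 1: Parameters.} Take $\beta,b$ from Lemma \ref{clusters}, $M,\alpha$ from Lemma \ref{osc}, and $\kappa$ from \eqref{NC}. Put
\[
\alpha_0=\tfrac12\min\{\alpha,\beta,\kappa\},\qquad K=\lceil(8\Lambda+2)/\alpha_0\rceil.
\]
For $j=K,K-1,\dots,1$ define
\[
G_K=M,\qquad L_j=bG_j,\qquad G_{j-1}=G_j+L_j+2M.
\]
These are fixed multiples of $n$. Let $n=\lfloor c_1\log R\rfloor$ and $T=\lfloor(\log R-6W)/\lambda\rfloor$, where $c_1>0$ is so small that $T\ge G_0$ for large $R$. Then $T\lesssim n$ and
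\begin{equation}\label{freq}
e^{6W}\le Re^{-\lambda T}\le e^{6W+\lambda}.
\end{equation}

\emph{Step 2: Resampling.} Let $\ii$ be a random infinite word. In $\ii|_T$, mark $K$ consecutive blocks of lengths $L_1+2M,\dots,L_K+2M$, the last of which ends at time $T$. Apply Lemma \ref{clusters} with $G=G_j$ to the middle $L_j$ letters of block $j$. If they belong to one of the sets $I^{L_j-k(\CC)}\CC$, call the block \emph{clustered}, and write $\CC_j=\CC$ and $k_j=k(\CC)$. The block then has the form
\[
\pre_j\uu_j\zz_j\vv_j,\qquad\zz_j\in\CC_j,\qquad|\uu_j|=|\vv_j|=M.
\]
Exactly $t_j=T-G_j-k_j$ letters of $\ii$ precede $\zz_j$. Write $\delta^{(j)}=e^{-\lambda(k_j+G_j)}=e^{-\lambda(T-t_j)}$ for the upper bound in \eqref{cluster}. Prescribing $\CC_j$ restricts only the letters of $\zz_j$. So, given $\CC_j$, the letters of $\pre_j$, $\uu_j$, and $\vv_j$ are still independent with law $p$.

Fix a representative in every cluster, and let $\ii^0$ be obtained from $\ii$ by replacing each $\zz_j$ by the representative $\zz_j^0$ of $\CC_j$. The word $\ii^0$ determines which blocks are clustered, and it determines their clusters. Given $\ii^0$, the words $\zz_j$ are independent and uniformly distributed on $\CC_j$.

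Put $\ell_t=A_{\ii|_t}^T\theta$ and $\ell^0_t=A_{\ii^0|_t}^T\theta$. Let $\Gamma$ be the event that all blocks are clustered and
\begin{equation}\label{typ}
\bigl|\log|\ell^0_t|+\lambda t\bigr|\le2n
\end{equation}
for $t=t_j-M$ and $t=t_j$, for all $j$. This event is determined by $\ii^0$. We claim that $\PP(\Gamma)\ge1-e^{-cn}$.

By Lemma \ref{clusters}, \eqref{LD}, and $T\lesssim n$, with probability at least $1-e^{-cn}$ all blocks are clustered and $|\log|\ell_t|+\lambda t|\le n$ for every $t\le T$. (For $t\le n/\Lambda$ this inequality is automatic.) Assume this, and let $t\in\{t_j-M,t_j\}$. Replace the clustered words that precede time $t$ one at a time, starting from the last. By \eqref{cluster},
\[
|\ell_t-\ell^0_t|\le\sum_{j'<j}|\ell_{t_{j'}}|\,\delta^{(j')}\le Ke^{-\lambda T+n}.
\]
On the other hand, $t\le T-M$ and $\lambda M\ge M\log(1/\ua)\ge9n$, so $|\ell_t|\ge e^{-\lambda T+8n}$. Hence $|\ell_t^0|$ and $|\ell_t|$ differ by a factor of at most two, and the claim follows.

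\emph{Step 3: A sum of independent variables.} Work on $\Gamma$. Replacing the words $\zz_j$ one at a time, now starting from the first, we get the identity
\[
\ip\theta{\pi(\ii)}=\ip\theta{\pi(\ii^0)}+\sum_{j=1}^K\ip{\ell^0_{t_j}}{(f_{\zz_j}-f_{\zz_j^0})(y_j)},\qquad y_j=\pi(\sigma^{t_j+k_j}\ii).
\]
The point $y_j$ is within $\ua^M\le e^{-9W}$ of $x_j=f_{\vv_j}(0)$. Define
\[
Y_j=\ip{\ell^0_{t_j}}{(f_{\zz_j}-f_{\zz_j^0})(x_j)},\qquad D=Ke^{-\lambda T+2n}.
\]
Given $\ii^0$, the variables $Y_j$ are independent. By \eqref{cluster} and \eqref{typ}, we have $|Y_j|\le D/K$, and $\ip\theta{\pi(\ii)}$ differs from $\ip\theta{\pi(\ii^0)}+\sum_jY_j$ by at most $De^{-9W}$. By \eqref{freq},
\begin{equation}\label{RD}
e^{6W}\le RD\lesssim e^{8W}.
\end{equation}
Let $\rho$ be the conditional law of $\sum_jY_j$ given $\ii^0$. Since $\|\omega_R(\cdot+s)-\omega_R\|_{L^1}\lesssim R|s|$, the triangle inequality gives
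\begin{equation}\label{split}
\|\omega_R*\mu_\theta\|_{L^1}\lesssim e^{-cn}+e^{-W}+\EE\bigl[1_\Gamma\|\omega_R*\rho\|_{L^1}\bigr].
\end{equation}
The measure $\rho$ is supported in $[-D,D]$. We use Cauchy--Schwarz and Plancherel on $[-2D,2D]$, and the decay of $\omega$ outside this interval, to obtain
\begin{equation}\label{planch}
\|\omega_R*\rho\|_{L^1}\lesssim\frac1{RD}+\Bigl(D\int_{R/2\le|\xi|\le2R}\prod_{j=1}^K\Phi_j(\xi)\,d\xi\Bigr)^{1/2},
\end{equation}
where
\[
\Phi_j(\xi)=\bigl|\EE[e^{\im\xi Y_j}\mid\ii^0]\bigr|^2=\frac1{N^2}\sum_{\zz,\zz'\in\CC_j}\cos\ip{\xi\ell^0_{t_j-M}}{A_{\uu_j}(f_\zz-f_{\zz'})(x_j)}.
\]

\emph{Step 4: Each factor is small on average.} Fix $\xi$ with $R/2\le|\xi|\le2R$. Let $\Psi_j\ge0$ be given by the last formula when block $j$ is clustered and \eqref{typ} holds at $t=t_j-M$, and let $\Psi_j=0$ otherwise. Then $\Psi_j$ depends only on the letters up to the end of block $j$, and $\Psi_j=\Phi_j(\xi)$ on $\Gamma$.

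Condition on the letters before block $j$, on $\CC_j$, and on $\pre_j$. This fixes $\zeta=\xi\ell^0_{t_j-M}$ and leaves $\uu_j$ and $\vv_j$ independent and random. We may assume that \eqref{typ} holds at $t_j-M$. The terms with $\zz=\zz'$ contribute $1/N\le e^{-\beta n}$. For $\zz\ne\zz'$ put $\psi=f_\zz-f_{\zz'}$ and $y=\psi(x_j)$. All points of $E_{\vv_j}$ are within $e^{-9W}$ of $x_j$, so \eqref{NC} shows that $|y|\ge e^{-W}\|\psi\|$ outside a set of words $\vv_j$ of probability $O(e^{-\kappa W})$. For the remaining words $\vv_j$ we have $e^{-2W}\delta^{(j)}\le|y|\le\delta^{(j)}$. Together with \eqref{freq} and \eqref{typ} this gives
\[
e^{W}\le|\xi|e^{-\lambda T-2n-2W}\le|\zeta||y|e^{-\lambda M}\le|\xi|e^{-\lambda T+2n}\le e^{9W}.
\]
Lemma \ref{osc} now bounds the average over $\uu_j$ by $e^{-\alpha n}$. Consequently, for large $n$, the conditional expectation of $\Psi_j$ given the letters before block $j$ is at most
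\[
e^{-\beta n}+O(e^{-\kappa W})+e^{-\alpha n}\le e^{-\alpha_0n}.
\]
Integrating out the blocks from the last to the first, we get
\[
\EE\Bigl[1_\Gamma\prod_j\Phi_j(\xi)\Bigr]\le\EE\prod_j\Psi_j\le e^{-K\alpha_0n}\le e^{-8W-2n}.
\]
By \eqref{RD}, \eqref{planch}, and Jensen's inequality, the expectation in \eqref{split} is $O(e^{-n})$. Since $n=\lfloor c_1\log R\rfloor$, this proves \eqref{besov}.
\end{proof}

\subsection{Gaps in projections}
We now pass from the measure to the set. In this subsection the system is strongly irreducible and proximal. The first lemma is also a consequence of the subsystem construction of Morris and Shmerkin \cite{MSh}, if one allows subsystems; we give a direct proof of the form we need.

\begin{lemma}\label{aux}
If $\dimaff>1$, then some iterate $\{f_\ww\}_{\ww\in I^{k'}}$ admits a positive probability vector $q$ whose entropy exceeds its first Lyapunov exponent.
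\end{lemma}

\begin{proof}
There is $P>0$ such that $\Sigma_k=\sum_{\ww\in I^k}\|A_\ww\|\ge e^{kP}$ for all large $k$. Let $l=\lceil\sqrt k\rceil$, and put $q_{\ww\vv}=\|A_\ww\|p_\vv/\Sigma_k$ for $\ww\in I^k$ and $\vv\in I^l$. The entropy of $q$ is at least $\log\Sigma_k-\EE_q\log\|A_\ww\|$.

For each $\ww$ there is a unit vector $e_\ww$ such that $|A_\ww y|\ge\|A_\ww\||\ip{e_\ww}y|$ for all $y$. Let $x\in S^1$. By \eqref{LD}, we have $|A_\ww A_\vv x|\ge\|A_\ww\|e^{-(\lambda_1+2)l}$ outside a set of words $\vv$ of probability $O(e^{-cl})$, and always $|A_\ww A_\vv x|\ge\|A_\ww\|\la^{k+l}$. Hence
\[
\inf_{x\in S^1}\EE_q\log|A_{\ww\vv}x|\ge\EE_q\log\|A_\ww\|-o(k).
\]
The left side is at most $-\lambda_1(q)$. The entropy of $q$ thus exceeds $\lambda_1(q)$ by at least $kP-o(k)$.
\end{proof}

\begin{proposition}\label{gaps}
If $\dimaff>1$, then there are $C>0$ and $0<\gamma<1$, depending only on the system, such that
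\[
\LL\{s:0<\dist(s,E^\theta)\le r\}\le Cr^\gamma\qquad\text{for all }\theta\in S^1\text{ and }0<r\le1.
\]
\end{proposition}

\begin{proof}
An iterate of the system has the same attractor and is again strongly separated, strongly irreducible, and proximal. By Lemma \ref{aux} and Theorem \ref{ac}, each $E^\theta$ carries a probability density $g$ with $\|g(\cdot+r)-g\|_{L^1}\le C|r|^\eta$, uniformly in $\theta$. Let $g_j$ be obtained by averaging $g$ over the dyadic intervals of length $2^{-j}$. Then $\|g-g_j\|_{L^1}\lesssim2^{-j\eta}$. Put $\gamma_0=\eta/4$.

\emph{Step 1.} We show that $[-1,1)\setminus E^\theta$ can be covered by intervals $J\subset[-1,1]$ with
\begin{equation}\label{cover}
\sum|J|\le2-c,\qquad\sum|J|^{1-\gamma_0}\le C.
\end{equation}
Fix a large $j_0$. Take the dyadic intervals of length $2^{-j_0}$ in $[-1,1)$ on which $g_{j_0}<\frac18$. For each $j\ge j_0$, take also the dyadic intervals of length $2^{-j-1}$ on which $|g_{j+1}-g_j|>2^{-j\eta/2}$. For given $j$ these have total length $O(2^{-j\eta/2})$, which gives the second bound in \eqref{cover}. At an uncovered point, $g_j\ge\frac18-\sum_{l\ge j_0}2^{-l\eta/2}>0$ for all $j\ge j_0$, so the point belongs to $E^\theta$.

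For the first bound, fix $j_1$ with $\|g-g_{j_1}\|_{L^1}\le\frac14$ for all $\theta$, and let $U=\{g_{j_0}\ge\frac18\}$. Then $\frac34\le\int_Ug\le\frac14+2^{j_1}\LL(U)$, so $\LL(U)\ge2^{-j_1-1}$. It suffices to choose $j_0$ so large that the intervals of the second kind have total length at most $2^{-j_1-2}$.

\emph{Step 2.} Let $Q$ be an interval with $|Q|\le1$. If the middle half of $Q$ misses $E^\theta$, let $Q_0$ be the middle quarter of $Q$ and take the two components of $Q\setminus Q_0$.

Otherwise put $Q_0=\emptyset$. Choose a point of $E$ that projects into the middle half of $Q$, and let $\uu$ be the shortest prefix of its address with $2|A_\uu^T\theta|\le|Q|/4$. The interval $S_\uu([-1,1])$ from \eqref{rescale} lies in $Q$ and has length at least $\la|Q|/4$. Take the components of its complement in $Q$, together with the images under $S_\uu$ of the intervals that Step 1 provides for $\theta_\uu$.

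In both cases we have covered $Q\setminus(E^\theta\cup Q_0)$, up to a null set, by intervals $J\subset Q$ with $\sum|J|/|Q|\le1-c$ and $\sum(|J|/|Q|)^{1-\gamma_0}\le C$. By H\"older's inequality, if $\gamma>0$ is small enough then
\[
\sum(|J|/|Q|)^{1-\gamma}\le(1-c)^{1-\gamma/\gamma_0}C^{\gamma/\gamma_0}\le1-\gamma.
\]

\emph{Step 3.} Fix $\theta$ and $r$, and let
\[
X=\sup_{|Q|\le1}|Q|^{\gamma-1}\int_{Q\setminus E^\theta}(\dist(s,E^\theta)+r)^{-\gamma}\,ds\le r^{-\gamma}.
\]
On $Q_0$ the distance to $E^\theta$ is at least $|Q|/8$. Step 2 therefore gives $X\le2+(1-\gamma)X$, that is, $X\le2/\gamma$. The proposition follows from Markov's inequality on four unit intervals covering $[-2,2]$.
\end{proof}

The next lemma lets us transfer this estimate to measures of dimension one or slightly less. It is a variant of the continuity of $L^q$ dimensions at $q=1$, proved for self-similar measures by Shmerkin and Solomyak \cite{SS}.

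\begin{lemma}\label{small}
If $0<\eps<1$ and $\dimh\mu>1-\eps$, then there are $C,\tau>0$ such that
\begin{equation}\label{smallsets}
\mu_\theta(Z)\le C\bigl(r^{-\eps}\LL([Z]_r)\bigr)^\tau
\end{equation}
for all $\theta\in S^1$, all $r>0$, and all Borel sets $Z\subset\R$.
\end{lemma}

\begin{proof}
Let $\mathcal D_\rho$ be the partition of $\R$ into the intervals $[k\rho,(k+1)\rho)$. The quantity
\[
H(\theta,\rho,\tau)=\Bigl(\sum_{J\in\mathcal D_\rho}\mu_\theta(J)^{1/(1-\tau)}\Bigr)^{(1-\tau)/\tau}
\]
is continuous in $\theta$, because lines have zero $\mu$-measure. As $\tau\downarrow0$, it decreases to $\exp\sum_J\mu_\theta(J)\log\mu_\theta(J)$. By (D2) and compactness, there are $0<\tau<1$ and $0<\rho_0<\rho_1<1$ such that every $\theta$ admits $\rho\in[\rho_0,\rho_1]$ with
\begin{equation}\label{renyi}
H(\theta,\rho,\tau)\le\la\rho^{1-\eps}/7.
\end{equation}

For $r\ge\rho_0$, the inequality \eqref{smallsets} holds trivially with $C=1/\rho_0$. By induction it suffices to prove it, with the same $C$, for a given $r<\rho_0$, assuming that it holds for all radii at least $r/\rho_1$. Fix $\theta$ and the corresponding $\rho$. Let $\uu$ range over the minimal words with $\rho_\uu=|A_\uu^T\theta|\le\rho$, so that $\rho_\uu>\la\rho$. By \eqref{rescale} and the inductive hypothesis,
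\[
\mu_\theta(Z)=\sum_\uu p_\uu\,\mu_{\theta_\uu}\bigl(S_\uu^{-1}(Z\cap E^\theta_\uu)\bigr)\le C\sum_\uu p_\uu\bigl(r^{-\eps}\rho_\uu^{\eps-1}\LL([Z\cap E_\uu^\theta]_r)\bigr)^\tau.
\]
If $E^\theta_\uu$ meets $J\in\mathcal D_\rho$, then $[E^\theta_\uu]_r$ lies in the concentric interval $7J$. Hence, by H\"older's inequality,
\[
\mu_\theta(Z)\le C\Bigl(\frac{r^{-\eps}\rho^{\eps-1}}{\la}\Bigr)^\tau\sum_{J\in\mathcal D_\rho}\mu_\theta(J)\LL([Z]_r\cap7J)^\tau\le C\Bigl(\frac{r^{-\eps}\rho^{\eps-1}}{\la}\,H(\theta,\rho,\tau)\,7\LL([Z]_r)\Bigr)^\tau.
\]
Now \eqref{renyi} gives \eqref{smallsets}.
\end{proof}

\subsection{From gaps to fibers}
For $\zeta\in S^1$, $\jj\in I^*$, and $\rho>0$, let
\[
F(\zeta,\jj,\rho)=\{s\in\R:\dist(s,E_\jj^\zeta)=\rho\}.
\]
We say that {\bf gaps are rare} for $\theta\in S^1$ if for all $\jj\in I^*$ and $H\in\N$ there are $C,\kappa>0$ such that
\begin{equation}\label{rare}
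\mu_\zeta\bigl([F(\zeta,\jj,\rho)]_{H\rho}\bigr)\le C\rho^\kappa\qquad\text{for all }\zeta\in\{\theta_\uu:\uu\in I^*\}\text{ and }0<\rho<1.
\end{equation}

\begin{lemma}\label{fibers}
Suppose that $\lambda_1<\lambda_2$ and that gaps are rare for $\theta$. Then, for almost every $\ii$ with $\ip\theta{\vartheta(\ii)}\ne0$, every blow-up at $x=\pi(\ii)$ is invariant under translations along $\vartheta=\vartheta(\ii)$.
\end{lemma}

\begin{proof}
Put $\tau=(\lambda_2-\lambda_1)/2$ and $w_n=|A_{\ii|_n}^T\theta|$. The direction $\theta_{\ii|_n}$ is independent of $\pi(\sigma^n\ii)$, which has law $\mu$. The bounds \eqref{rare} have a finite sum over all $n$ and all $\rho\in\{2^{-k}:k\in\N\}$ with $\rho\le e^{-\tau n}$. By the Borel--Cantelli lemma and \eqref{rescale}, almost every $\ii$ has the following property. For all $\jj$ and $H$, all large $n$, and all such $\rho$,
\begin{equation}\label{omit}
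\dist(s,E^\theta_{\ii|_n\jj})\ne w_n\rho\qquad\text{whenever }|s-\ip\theta x|\le Hw_n\rho.
\end{equation}
Fix such an $\ii$ for which the Lyapunov exponents and $\vartheta$ exist and $\ip\theta\vartheta\ne0$. Then $w_n\ge\alpha_1(\ii|_n)|\ip\theta{\vartheta_1(\ii|_n)}|\gtrsim\alpha_1(\ii|_n)$ for large $n$.

Let $T$ be a blow-up along $(t_l)$, and let $z\in T$ and $u\in\R$. Choose $x_l\in E$ with $(x_l-x)/t_l\to z$. Let $n=n(l)$ be the largest integer with $d\,\alpha_2(\ii|_n)>(|z|+1)t_l$. Then $n\to\infty$, and $\alpha_2(\ii|_n)$ is comparable to $t_l$. The distance from $E_{\ii|_n}$ to the rest of $E$ is at least $d\,\alpha_2(\ii|_n)$, so $x_l\in E_{\ii|_n}$ for large $l$.

Fix $k\in\N$ and an integer $H\ge2^{k+1}(|z|+|u|+1)$. Let $\jj=\jj(l)\in I^k$ satisfy $x_l\in E_{\ii|_n\jj}$, and choose a power of two $\rho$ with $2^{-k-1}t_l<w_n\rho\le2^{-k}t_l$. Since $\rho\lesssim\alpha_2(\ii|_n)/\alpha_1(\ii|_n)$, the property \eqref{omit} applies for large $l$. The interval in \eqref{omit} contains $\ip\theta{x_l}$, where the distance function vanishes. By continuity, this function is less than $w_n\rho$ on the whole interval. The interval also contains $\ip\theta{x_l+t_lu\vartheta}$. Hence there is $y_l\in E_{\ii|_n\jj}$ such that
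\[
|\ip\theta{v_l}|\le2^{-k},\qquad\text{where }v_l=\frac{y_l-x_l}{t_l}-u\vartheta.
\]
Moreover, $y_l-x_l\in A_{\ii|_n}(B(0,2\ua^k))$, so
\[
|\ip{\vartheta_2(\ii|_n)}{v_l}|\le2\ua^k\alpha_2(\ii|_n)/t_l+|u||\ip{\vartheta_2(\ii|_n)}\vartheta|\le C\ua^k+o(1).
\]
The direction $\vartheta_2(\ii|_n)$ converges to the normal of $\vartheta$, which is not parallel to $\theta$. Therefore $\limsup_l|v_l|\le C(2^{-k}+\ua^k)$ with $C$ independent of $k$. All accumulation points of $(y_l-x)/t_l$ lie in $T$, so $\dist(z+u\vartheta,T)\le C(2^{-k}+\ua^k)$. Letting $k\to\infty$ shows that $z+u\vartheta\in T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (A). Then $\dimaff\ge\dimh\mu\ge1$, and (D3) rules out $\dimaff=1$. So $\dimaff>1$, which is also true if $\dimh E>1$. Let $\gamma$ be as in Proposition \ref{gaps}. From now on we use only that $\dimh\mu>1-\gamma$, so that the last assertion of the theorem is covered too. Choose $0<\eps<\gamma$ with $\dimh\mu>1-\eps$.

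Fix $\jj$ and $H$, and write $F=F(\zeta,\jj,\rho)$. The points of $[F]_{\rho/2}$ lie at a positive distance, at most $2\rho$, from $E^\zeta_\jj$. By Proposition \ref{gaps} and \eqref{rescale},
\[
\LL([F]_{(H+1)\rho})\le2(H+1)\LL([F]_{\rho/2})\le C_{\jj,H}\,\rho^\gamma.
\]
Lemma \ref{small}, applied with $Z=[F]_{H\rho}$ and $r=\rho$, gives \eqref{rare} with $\kappa=(\gamma-\eps)\tau$. So gaps are rare for every $\theta$. Since $\ip\theta{\vartheta(\ii)}\ne0$ almost surely, Lemmas \ref{fibers} and \ref{screen} finish the proof in this case.

Assume (B). By \eqref{rescale}, each $\zeta=\theta_\uu$ satisfies the interval hypothesis with the same constant $c_0$. Fix $\jj$. As $F(\zeta,\jj,\rho)\subset[\partial E^\zeta_\jj]_\rho$, the estimate \eqref{rare} follows once we verify the hypothesis of Lemma \ref{avoid} for $\partial E^\zeta_\jj$, uniformly in $\zeta$.

Given a word $\ww$, let $J\subset E^\zeta_\ww$ be an interval of length $c_0|A_\ww^T\zeta|\le2$. If the middle half of $J$ misses $E^\zeta_\jj$, then the midpoint of $J$ is at distance at least $|J|/4$ from $\partial E_\jj^\zeta$. Otherwise, take a point of $E_\jj$ that projects into the middle half of $J$, and let $E_{\jj\vv}$ be the first subcylinder of $E_\jj$ that contains it and satisfies $2|A_{\jj\vv}^T\zeta|\le|J|/4$. Then $E^\zeta_{\jj\vv}\subset J\cap E^\zeta_\jj$, and $E^\zeta_{\jj\vv}$ contains an interval of length at least $c_0\la^{|\jj|+1}|J|/8$. The midpoint of that interval is the required point. Thus gaps are rare for $\theta$.

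Lemma \ref{fibers} now gives the invariance of blow-ups on a set of positive measure. By ergodicity, for almost every $\ii$ some shift $\sigma^n\ii$ lies in this set. Near $\pi(\ii)$ the set $E$ coincides with $f_{\ii|_n}(E)$, so the blow-ups at $\pi(\ii)$ are the images under $A_{\ii|_n}$ of those at $\pi(\sigma^n\ii)$. By \eqref{equiv} they are invariant under translations along $\vartheta(\ii)$, and Lemma \ref{screen} applies.
\end{proof}

\section{Discussion}\label{sec:discussion}

We first prove the corollary from the introduction. The unperturbed set in it is the one used in \cite[Example 4.5]{KKR}.

\begin{proof}[Proof of Corollary \ref{cor}]
If $A_i=D$ for all $i$, then $E$ is a product of two porous subsets of the line. Every blow-up is again such a product and contains no segment. Here $\dimh\mu=\log2/\log3+\frac12>1$.

Strong separation persists under small perturbations. So does the inequality $\lambda_1\le\frac12(\lambda_1+\lambda_2)<\log4=h$, because $\lambda_1+\lambda_2=-\sum_ip_i\log|\det A_i|$ is close to $\log12$. By (D1), Theorem \ref{main}(A) applies to every small perturbation that is strongly irreducible and proximal.

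Finally, a narrow cone around the horizontal axis is invariant under all $A_i$ and $A_i^T$, and it contains $\vartheta(\ii)$ almost surely. For $\zeta$ in this cone, $E^\zeta$ has a gap near $\frac12$. By \eqref{rescale}, no $E^{\vartheta(\ii)}_\jj$ is an interval.
\end{proof}

The next example shows that the bound on the dimension in (A) is optimal.

\begin{example}\label{ex:sharp}
Let $0<a<\frac12$ and $f_\pm(x)=A_\pm x\pm(1-a,0)$, where $(A_+,A_-)$ is a strongly irreducible and proximal pair of matrices very close to $\diag(a,a/2)$. Let $p=(\frac12,\frac12)$ and $\theta=(1,0)$. A narrow cone around $\theta$ is strictly invariant under $A_\pm^T$, so $\|A_\jj\|\lesssim|A_\jj^T\theta|$ for all $\jj$. For $\zeta$ in this cone, the convex hulls of $E^\zeta_+$ and $E^\zeta_-$ are at distance at least $1-2a$ from each other.

By \eqref{rescale}, the hulls of the two children of any $E^\theta_\jj$ are then at distance at least $(1-2a)|A_\jj^T\theta|$. It follows that $E^\theta$ is porous and that $E$ is the graph of a Lipschitz function on $E^\theta$. Every blow-up is therefore a Lipschitz graph over a porous set, and no tangent set at any point contains a segment. By (D1), $\dimh\mu$ is as close to $\log2/\log(1/a)$ as we wish, and this number tends to one as $a\uparrow\frac12$.
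\end{example}

Two questions remain open for strongly irreducible and proximal systems. First, suppose that $\dimh E>1$ but $\dimh\mu\le1-\gamma$. The proof of Proposition \ref{gaps} shows that every projection of $E$ has positive length, and the proposition itself shows that small gaps are sparse. We have not shown that the projections contain intervals, which by (B) would give fibered tangents for every $p$ if it held uniformly in the direction. Second, Example \ref{ex:sharp} shows only that the conclusion can fail below dimension one. We do not know whether it fails for every system with $\dimh E<1$.

\end{document}
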